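# A counterexample to the minimizing Sard conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r\ge 3$ we construct a complete, smooth, equiregular sub-Riemannian structure of rank $r$ on some $\mathbb R^N$, a point $o$, and a set of positive Lebesgue measure such that all minimizers from $o$ to this set are strictly abnormal. This disproves the minimizing Sard conjecture. In the same example, the distance from $o$ fails to be differentiable or locally semiconcave on a set of positive measure, and optimal transport from an absolutely continuous measure is not unique.

## 1. Introduction

Consider a complete sub-Riemannian manifold with distance $d$ and a point $o$. A horizontal curve from $o$ is *singular*, or *abnormal*, if it is a critical point of the endpoint map. Every minimizer is normal or singular. It is *strictly abnormal* if it is not normal.

In the absence of nonconstant singular minimizers, $d(o,\cdot)$ is locally semiconcave away from $o$ [CR, FR]. Montanari and Morbidelli [MM] showed that semiconcavity fails at endpoints of singular minimizers in step-two groups and in the Engel group. In step-two groups a horizontal form of it survives [DLZ]. In these examples the bad points form a null set, and the basic question is whether they always do.

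**Minimizing Sard conjecture** ([RT, Conjecture 1], [Ag2, Problem III]). *The endpoints of singular minimizers from $o$ form a set of measure zero.*

The conjecture is equivalent to almost everywhere differentiability of $d(o,\cdot)$ [BR, Ri]. The best previous results for general smooth structures are the following.

* The set of these endpoints is closed and has empty interior (Agrachev [Ag1], after Rifford and Trélat [RT]).
* Generic structures of rank at least three have no nonconstant singular minimizers (Chitour, Jean and Trélat [CJT]).
* The conjecture holds if the minimizers to almost every point have Goh-rank at most one, and in particular in corank two (Rifford [Ri]).
* For *all* singular curves, minimizing or not, the Sard conjecture was disproved by Lerario, Rizzi and Tiberio [LRT]. Their example satisfies the minimizing conjecture. Wang and Zelenko [WZ] gave an equiregular example and do not address minimizers.

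We prove that the minimizing conjecture is false, even for equiregular structures.

**Theorem 1.** *For every $r\ge3$ there are $N$, a complete $C^\infty$ sub-Riemannian structure of rank $r$ on $\mathbb R^N$, a point $o$, and a compact set $K$ of positive Lebesgue measure with the following properties.*

*(a) The distribution is equiregular. Its growth vector is everywhere the maximal one for rank $r$ and dimension $N$.*

*(b) Every minimizer from $o$ to a point of $K$ is strictly abnormal.*

*(c) For every $q\in K$,*
$$\liminf_{q'\to q}\frac{d(o,q')-d(o,q)}{|q'-q|^{1/2}}<0 .$$
*Hence $d(o,\cdot)$ is not differentiable at $q$, and it is neither Lipschitz nor semiconcave in any neighbourhood of $q$.*

*(d) There are points $o^+\ne o^-$ such that $d(o^+,\cdot)=d(o^-,\cdot)$ on $K$.*

By (d), every coupling between normalized Lebesgue measure on $K$ and $\frac12(\delta_{o^+}+\delta_{o^-})$ is optimal for the cost $d^2$. So the uniqueness theorems for optimal transport in [AL, FR] do not extend to all sub-Riemannian manifolds.

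The dimension $N$ is very large and the structure is not analytic. We make no claim about rank two, analytic structures or Carnot groups.

**Idea of the proof.** A strictly abnormal minimizer can be shortened by $\delta$ while its endpoint moves by $O(\delta^2)$. So the distance has to fall with infinite slope along a curve issuing from each point of $K$. The Denjoy–Young–Saks theorem forbids this along the integral curves of a smooth vector field. In Sections 2 and 3 we achieve it along a rough field of rays. We build a set of points $p$ of positive measure, each carrying a slope $\theta$ and a height $h$, such that the height drops steeply along the ray from $p$ with slope $\theta$.

In Section 4 we build a control system that computes $(p,\theta,h)$ from infinitely many binary choices. A curve that takes shortcuts during the computation raises a nonnegative variable $D$, and this pushes $p$ along the ray. A final phase lets the auxiliary variables vary freely and converts height into length. Section 5 shows that the loss in height outweighs every shortcut. Section 6 lifts the system to an equiregular structure.

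The accumulating binary choices follow Kupka [Ku] and [LRT]. The nonnegative penalty is the mechanism behind Martinet and Engel minimizers [LS, MM], and the final phase resembles the branching in [MR]. Defining heights by longest chains resembles the width functions of [ACP]. Section 6 uses a lemma of [HM] and a transversality argument in the style of [PS].

**Conventions.** We write $|\cdot|$ for the maximum norm of a vector or matrix, the Euclidean norm of a control, and the measure of a set. The positive constants $c,C$ may change from line to line. They never depend on the parameters $m,k,k_0,k_1,\varepsilon$ used below.

## 2. A finite pattern

Put $n=11000$ and $L=100$. For an integer $m$ put $R=m^2L^m$. A *cell* is a set
$$Q=\{(y_Q+y,\ z_Q+y\vartheta_Q+z):\ 0\le y<1/R,\ z\in[0,R^{-10})^n\}\subset\mathbb R\times\mathbb R^n$$
with $y_Q\in R^{-1}\mathbb Z$ and $|\vartheta_Q|\le 1/(2R)$. Write $Q'\to Q$ if $y_Q>y_{Q'}$ and $Q$ contains a point $(y,z)$ with
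$$|z-z_{Q'}-(y-y_{Q'})\vartheta_{Q'}|\le R^{-8}.$$

**Proposition 2.** *For all large $m$ there is a family of disjoint cells in $[1/m,1-1/m]^{1+n}$, of total volume at least $1-C/m$, and there are integers $0\le l(Q)\le R^{1/20}$ such that $Q'\to Q$ implies $l(Q')\ge l(Q)+1$.*

*Proof.* **Step 1: a planar direction field.** On $\mathbb R^2$, with coordinates $(y,z)$, put $\vartheta_0=0$. For $0\le j<m$ define
$$f_j=RL^{2j}(z-\vartheta_jy),\qquad s_j=f_j\bmod 1\in[0,1),\qquad \vartheta_{j+1}=\vartheta_j+\frac{\operatorname{sgn}(s_j-\frac12)}{10RL^j},$$
where $\operatorname{sgn}0=1$. Let $\vartheta=\vartheta_m$. Summing a geometric series gives
$$RL^j(\vartheta-\vartheta_j)\operatorname{sgn}(s_j-\tfrac12)\in[\tfrac1{11},\tfrac19].\tag{1}$$
Write $\langle s\rangle=\operatorname{dist}(s,\frac12\mathbb Z)$ and $\eta=1/(20L)$. For $0\le j<m$ let
$$U_j=\{\,|s_j-\tfrac12|<\eta,\ \text{ and }\langle s_i\rangle>2L^{i-j}\text{ for all }i<j\,\}.$$

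**Step 2: paths.** A *path* is a finite sequence in $\mathbb R^2$ with
$$q_{a+1}=q_a+\lambda_a(1,\vartheta(q_a))+(0,\epsilon_a),\qquad \sum_a|\epsilon_a|\le R^{-5}.$$
If $\vartheta_j$ is constant on the path, then
$$f_j(q_{a+1})-f_j(q_a)=\lambda_aL^j\cdot RL^j(\vartheta-\vartheta_j)(q_a)+RL^{2j}\epsilon_a,\tag{2}$$
and the last terms have total size at most $R^{-2}$. If moreover $\sum|\lambda_a|\le\lambda$, where $\lambda\ge1/R$, then $f_j$ varies by at most $\lambda L^j/8$ on the path. Induction therefore gives the following.

**(A)** Suppose that $\sum|\lambda_a|\le\lambda$, that $\lambda\ge 1/R$, and that one point of the path has $\langle s_i\rangle>\lambda L^i$ for all $i<j$. Then $\vartheta_j$ is constant on the path.

We deduce a second fact.

**(B)** Suppose that the last step of a path has $|\lambda_a|\le1/R$, and that the other steps have $\lambda_a\ge0$ with sum in $(L^{-j-1},L^{-j}]$. Then the path does not end in $U_j$.

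Suppose it does. By (A) with $\lambda=2L^{-j}$, the function $\vartheta_j$ is constant on the path, and $f_j$ varies by at most $1/4$. So $f_j$ stays within $1/4+\eta$ of one number $f^*\in\frac12+\mathbb Z$. By (1) and (2), each forward step increases $|f_j-f^*|$ by at least $\lambda_aL^j/11$, up to the error term. At the last point we get
$$|f_j-f^*|\ge \frac1{11L}-m^{-2}-R^{-2}>\eta,$$
a contradiction.

**Step 3: probabilities.** Fix $y$ and take $z$ uniformly distributed in $[0,1)$. We claim that
$$\mathbb P(U_j)\ge\eta,\qquad |\operatorname{Cov}(1_{U_j},1_{U_{j'}})|\le C2^{-|j-j'|}.\tag{3}$$

The variable $s_0$ is uniform, and
$$s_{j+1}=L^2s_j-\operatorname{sgn}(s_j-\tfrac12)L^{j+2}y/10\pmod 1.$$
On each interval $[aL^{-2},(a+1)L^{-2})$ this map is a dilation onto $[0,1)$ followed by a rotation. It therefore preserves Lebesgue measure, and pushing a density forward multiplies its total variation by at most $2L^{-2}$. Imposing one condition $\langle s_i\rangle>2L^{i-j}$ on a density with values in $[0,1]$ adds at most $4$ to its variation.

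It follows that the law of $s_j$, restricted to the event that these conditions hold for all $i<j$, has a density of variation at most $10^{-3}$. Its mass is at least $1-8/99$. So this density is at least $1/2$, and $\mathbb P(U_j)\ge\eta$. The law of $s_j$ restricted to $U_j$ has a density of variation at most $3$.

Let $j<j'$ and $i_*=\lceil(j+j')/2\rceil$. Dropping the conditions with $i<i_*$ from $U_{j'}$ changes it by an event of probability at most $L^{i_*-j'}$. What remains is determined by $s_{i_*}$, so its covariance with $U_j$ is at most $3(2L^{-2})^{i_*-j}$ in absolute value. This proves (3).

**Step 4: the cells.** For $p=(y,z_1,\dots,z_n)$ put $\vartheta(p)=(\vartheta(y,z_i))_{i\le n}$ and
$$J(p)=\{j<m:\ (y,z_i)\notin U_j\text{ for all }i\}.$$
Fix $y$ and let $z$ be uniform in $[0,1)^n$. By (3), the cardinality $\#J(p)$ has mean at most $(1-\eta)^nm\le m/200$ and variance at most $Cm$.

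Call $p\in[2/m,1-2/m]^{1+n}$ *good* if $\#J(p)\le m/100$ and $\langle s_j(y,z_i)\rangle>m^{-2}$ for all $i,j$. By Chebyshev's inequality, the good points have volume at least $1-C/m$.

For each slope $\vartheta\in\mathbb R^n$, tile space by the grid with mesh $R^{-1}$ in $y$ and mesh $R^{-10}$ in $z-y\vartheta$. For each good $p$, select the tile of slope $\vartheta(p)$ that contains $p$. Apply (A) in each coordinate, to paths with one step, with $\lambda=1/R$ and $j=m$. It shows that the function $\vartheta$ is constant on each selected cell. Hence distinct selected cells are disjoint. They cover the good points and lie in $[1/m,1-1/m]^{1+n}$.

**Step 5: chains are short.** Let $Q_0\to Q_1\to\cdots$ be a chain of selected cells. It has at most $R$ members. Choose $q_0\in Q_0$, choose points $q_{a+1}\in Q_{a+1}$ witnessing the arrows, and choose good points $p_a\in Q_a$. Let $y_a$ be the first coordinate of $q_a$.

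For $a<b$, the sequence $q_a,\dots,q_b,p_b$ projects to a path in each plane $(y,z_i)$. By (B),
$$y_b-y_a\in(L^{-j-1},L^{-j}]\quad\Longrightarrow\quad j\in J(p_b).$$
Fix a set $J$ and consider the numbers $y_b$ with $J(p_b)=J$. Let $M_j$ be the largest number of them in a closed interval of length $L^{-j}$. Always $M_j\le LM_{j+1}$, and $M_j\le M_{j+1}$ if $j\notin J$. Also $M_m\le m^2+1$, since different cells of the chain have different $y_Q$. Thus $M_0\le(m^2+1)L^{m/100}$.

There are at most $e^{0.06m}$ sets $J$ with $\#J\le m/100$. So the chain has at most $(m^2+1)L^{m/100}e^{0.06m}\le R^{1/20}$ members. Define $l(Q)$ as the number of arrows in a longest chain starting at $Q$. ∎

## 3. Two Cantor sets

A *digit system* in a Lie group is a sequence of finite sets, defined for large $k$, whose $k$-th member has at most $2^{Ck^2}$ elements, all within $C2^{-ck^3}$ of the identity. We use the digits with $k\ge k_0$, where $k_0$ is large.

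### 3.1. Points with slopes and heights

Let $\mathbb H=\mathbb R\times\mathbb R^n\times\mathbb R^n\times\mathbb R$ with the group law
$$(y,z,\theta,h)(y',z',\theta',h')=(y+y',\,z+z'+y'\theta,\,\theta+\theta',\,h+h').$$
Write $p=(y,z)$ and $v(\theta)=(1,\theta)$.

**Proposition 3.** *There is a digit system $A_k\subset\mathbb H$ such that the set of infinite products $\mathcal A=A_{k_0}A_{k_0+1}\cdots$ has the following properties. Its projection to the variable $p$ has positive measure. For all $(p,\theta,h),(p',\theta',h')\in\mathcal A$ and $\Lambda\in[0,1]$,*
$$(\Lambda+|\theta'-\theta|)^{1/8}\le h'-h+C\,|p'+\Lambda v(\theta')-p|^{1/200}.\tag{4}$$

*Proof.* Apply Proposition 2 with $m=k^2$, and write $R_k$ for $R$. Put $d_k=(R_1\cdots R_k)^{-1}$. Then $\log(1/d_k)$ is asymptotic to a positive multiple of $k^3$. Let $A_k$ consist of the elements
$$\big(d_{k-1}y_Q,\ d_{k-1}^{10}z_Q,\ d_{k-1}^{9}\vartheta_Q,\ d_k^{1/10}l(Q)\big),$$
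one for each cell $Q$. This is a digit system.

Given a sequence of digits, let $(p_k,\theta_k,h_k)$ be its partial products, and put
$$\Phi_k(y,z)=p_k+(d_ky,\ d_ky\,\theta_k+d_k^{10}z).$$
The map $\Phi_{k-1}^{-1}\Phi_k$ sends $[0,1)^{1+n}$ onto the cell chosen at stage $k$. The sets $\Phi_k([0,1)^{1+n})$ are therefore nested and shrink to $p$. Since $\prod(1-C/k^2)>0$, the points $p$ form a set of positive measure. We also have
$$\Phi_k^{-1}(p)\in[(k+1)^{-2},\,1-(k+1)^{-2}]^{1+n},\qquad |\theta-\theta_k|\le d_k^9/R_{k+1}.\tag{5}$$

Let $e=|p'+\Lambda v(\theta')-p|$. If the two digit sequences agree, then $e\ge\Lambda$ and (4) is clear. Otherwise let them first differ at stage $k$, with cells $Q\ne Q'$. Then
$$\Lambda\le d_{k-1}+e,\qquad|\theta'-\theta|\le d_{k-1},\qquad|h'-h|\le d_{k-1}^{1/10}.$$
If $e\ge d_{k+1}^{10}$, then $e\ge d_{k-1}^{20}$, and (4) follows.

Suppose that $e<d_{k+1}^{10}$, and use the coordinates given by $(\Phi'_k)^{-1}$. By (5), the point $p$ lies within $2R_{k+1}^{-10}$ of a forward ray that starts in the cube in (5) and has slope at most $1/R_{k+1}$. But $p$ is not in $[0,1)^{1+n}$, because $Q$ and $Q'$ are disjoint. So its $y$-coordinate is at least $1$. That coordinate is at most $R_k$, and hence its $z$-coordinate has norm at most $3$. This gives $Q'\to Q$. Consequently
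$$h'-h\ge d_k^{1/10}-\sum_{i>k}d_i^{1/10}R_i^{1/20}\ge\tfrac12d_k^{1/10}\ge(3d_{k-1})^{1/8},$$
which proves (4). ∎

### 3.2. A Cantor set that is almost horizontal

The brackets of our system must generate the directions of $p$, without giving a cheap way to move $p$. The next construction serves this purpose.

Let $\nu=1200(n+4)$, and let $G$ be the group of lower unitriangular $\nu\times\nu$ real matrices, with identity $\mathbf 1$. It is a Carnot group, generated by the elementary subdiagonal matrices $Y_1,\dots,Y_{\nu-1}$. Denote its dilations by $\delta_\lambda$ and its Carnot–Carathéodory norm by $\|\cdot\|$. This norm is symmetric and subadditive, and it is comparable to $\max_{i>j}|g_{ij}|^{1/(i-j)}$. Let
$$G'=\{g:\ g_{ij}=0\text{ for }0<i-j<1200\},$$
a normal subgroup.

**Proposition 4.** *There is a digit system $B_k\subset G$ such that $\mathcal B=\cdots B_{k_0+1}B_{k_0}$ has the following properties. Its projection to $G/G'$ has positive measure. If $b,b'\in\mathcal B$, $\|g\|\le1$ and $b^{-1}gb'\in G'$, then*
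$$|b^{-1}gb'-\mathbf 1|\le C\|g\|^{600}.\tag{6}$$

*Proof.* Bars denote images in $G/G'$. The entries with $0<i-j<1200$ are coordinates on this group. Let $F$ be the cube on which they all lie in $[-\frac12,\frac12)$. Its right translates by integer points tile $G/G'$, as one sees by adjusting one diagonal at a time.

Put $r_k=2^{-k^3}$ and $F_k=\delta_{r_k}F$. Let $F_k^-$ be the closure of $\delta_{1-k^{-2}}F_k$. In the dilated tiling by translates $F_k\bar b$, keep the tiles contained in $F_{k-1}^-$. After rescaling by $\delta_{1/r_{k-1}}$, the tiles that meet $F$ have Euclidean diameter $O(r_k/r_{k-1})$. So the kept tiles fill a fraction $1-O(k^{-2})$ of $F_{k-1}$, and there are at most $2^{Ck^2}$ of them.

For each kept tile choose a lift $b\in G$ of $\bar b$ with $\|b\|\le Cr_{k-1}$. These lifts form $B_k$. The sets $F_k\bar b_k\cdots\bar b_{k_0}$ are nested, so the projection of $\mathcal B$ has positive measure.

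Suppose that the digits of $b$ and $b'$ first differ at stage $k$. Let $\bar a$ and $\bar a'$ be the images of the products of their later digits. Both lie in $F_k^-$, and $\bar g\bar a'\bar b_k'=\bar a\bar b_k$. Distinct tiles are disjoint, so $\bar g\bar a'\notin F_k$. Rescaling gives
$$\|g\|\ge ck^{-2}r_k\ge cr_{k-1}^2.$$
On the other hand, $\|b'b^{-1}\|\le Cr_{k-1}$. Hence $\|gb'b^{-1}\|\le C\|g\|^{1/2}$, and this also holds if all the digits agree. Since $gb'b^{-1}\in G'$, we obtain $|gb'b^{-1}-\mathbf 1|\le C\|g\|^{600}$. Conjugation by the bounded matrix $b$ gives (6). ∎

### 3.3. A subgroup of $G'$

Let $H$ be the group of maps of $\mathbb R\times\mathbb R^{1+n}$ of the form
$$[\alpha;c_0,c_1,c_2]:\ (\xi,p)\mapsto(\xi+\alpha,\ p+c_0+c_1\xi+c_2\xi^2).$$
It acts on the vectors $(1,\xi,\xi^2,p)$ by lower unitriangular matrices of size $n+4$. Placing these matrices in the rows and columns with indices divisible by $1200$ makes $H$ a closed subgroup of $G'$.

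Define $W$ by $e^{\lambda W}=[\lambda;0,0,0]$, and let $H_0$ be the abelian subgroup $\{[0;0,c_1,c_2]\}$. Composition gives
$$[\alpha;c_0,0,c_2]\ e^{\lambda W}\,[0;0,c_1',c_2']=[\alpha+\lambda;\ c_0+\lambda^2c_2,\ 2\lambda c_2+c_1',\ c_2+c_2'].\tag{7}$$

Let $\mathfrak s$ be a linear complement of the Lie algebra of $H$ in that of $G'$, with a fixed basis. For $\varsigma$ in a small ball of $\mathfrak s$ and $\mathsf h\in H$, the map
$$(\varsigma,\mathsf h)\mapsto e^{\varsigma}\,\mathsf h\tag{8}$$
is a diffeomorphism onto an open subset of $G'$.

Finally, let $C_k\subset\mathbb R\times\mathfrak s$ consist of the vectors with all coordinates in $2^{-k^3}\mathbb Z\cap[0,2^{-(k-1)^3})$. This is a digit system, and $\mathcal C=\sum_{k\ge k_0}C_k$ is a small cube.

## 4. The control system

The state space $M$ has coordinates $(t,\mu,g)$, where $t\in\mathbb R$, $g\in G$, and
$$\mu=(x,\sigma,D,w,\ p,\theta,h,\ \alpha,\varsigma)\in\mathbb R^4\times\mathbb H\times(\mathbb R\times\mathfrak s).$$
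It is diffeomorphic to a Euclidean space. The initial point is $o=(0,0,\mathbf 1)$. We call $(p,\theta,h)$, $g$ and $(\alpha,\varsigma)$ the *data*.

Number the elements of $A_k\times B_k\times C_k$ by $i\in\mathbb Z/n_k\mathbb Z$, where $n_k\le2^{Ck^2}$. Such a *digit* acts on the data by right multiplication, left multiplication and translation, respectively. This action is the time-one map of a vector field $V_{k,i}$, the sum of the three corresponding invariant fields. This field is affine in the data, with coefficients $O(2^{-ck^3})$.

### 4.1. The vector fields

Put
$$a_k=2^{-\lceil k^{5/2}\rceil},\qquad \xi_k=a_k^3,\qquad \Delta_k=4a_k^{10},\qquad P_k=2^{C_0k^2}.$$
Here the integer $C_0$ is so large that
$$(P_k-k^3)\Delta_k\ge n_k\Delta_k+n_{k-1}\Delta_{k-1}.\tag{9}$$
Note that $\Delta_{k-1}\in\Delta_k\mathbb Z$.

For $k\ge k_0$, *stage $k$* is the interval $[1-2^{-k},1-2^{-k-1}]$ of the $t$-axis. Divide it into $8P_k+1$ equal parts. Their middle thirds are called *windows*, and their common length is denoted by $\ell_k$. Thus $\ell_k\ge2^{-Ck^2}$. Each window $J$ carries a smooth function $\varphi_J(t)\ge0$, supported in $J$ and of integral one, obtained by rescaling one fixed function.

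The first $8P_k$ windows form $2P_k$ consecutive groups of four, called *bits*. Each bit consists of a *steering*, a *writing*, a second *steering*, and a *checking* window, in this order. The last window of the stage is the *reading* window.

Fix a smooth $\chi:\mathbb R\to[0,1]$, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$. For a window $J$ of stage $k$ put
$$V_J=\begin{cases}a_k(x^2-\xi_k^2)^2\,\partial_D+a_k(3\xi_k^2x-x^3)\,\partial_\sigma&\text{(writing)},\\ a_kx^4\,\partial_D&\text{(checking)},\\ \sum_{i\in\mathbb Z}\chi(\sigma/\Delta_k-i)\,V_{k,i}&\text{(reading)}.\end{cases}$$
Define
$$V=\sum_{J\text{ not steering}}\varphi_J(t)V_J,\qquad \beta(t)=\sum_{k\ge k_0}\ \sum_{J\text{ steering, of stage }k}a_k\varphi_J(t).$$
We have $k^2\ll k^{5/2}\ll k^3$. Therefore, on each compact set and for all $l,l'$,
$$\text{the terms of stage $k$ in $V$ and $\beta$ have $C^l$ norm at most }C_{l,l'}\,\ell_k^{\,l'}.\tag{10}$$
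In particular $V$ and $\beta$ are smooth, with bounds independent of $k_0$.

We also use a second system of coordinates $(t,\mu,\tilde g)$, where
$$\tilde g=g\ e^{\varsigma}\,[\alpha;\ p+(D+x^2)v(\theta),\ 0,\ v(\theta)]\ e^{wW}.\tag{11}$$
In these second coordinates, let $E_1,E_2,\dots$ be the following commuting vector fields: the coordinate fields of $\mu$, and the fields that generate right multiplication of $\tilde g$ by $H_0$, one for each coordinate of $(c_1,c_2)$. We also use the name of a variable as an index, as in $E_w$.

The symbols $\partial_x$ and $\partial_w$ always refer to the first coordinates. Thus $\partial_w=E_w+W$, where $W$ generates right multiplication of $\tilde g$ by $e^{\lambda W}$. We write $Y_j$ for the field that generates left multiplication of $g$, and hence of $\tilde g$, by $e^{\lambda Y_j}$.

In the first coordinates, let $Z_1,Z_2,\dots$ be the coordinate fields of $\mu$ other than $\partial_w$, together with a left-invariant frame of $G$.

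Let $\omega(t)=e^{-1/t}$ for $t>0$ and $\omega(t)=0$ otherwise. Put $e_i(t)=t^i\omega(t-t_i)$, where

* $t_i=2$ for the coordinates of $\mu$ other than $w$;
* $t_i=4$ for $w$;
* $t_i=6$ for the directions of $H_0$.

The control system is $\dot q=u_0X_0+u_1X_1+u_2X_2$, with
$$\begin{aligned}X_0&=\partial_t+V+\omega(3-t)\sum_jw^{\nu+j}Z_j,\\ X_1&=\beta(t)\,\partial_x+\sum_ie_i(t)E_i,\\ X_2&=\omega(5-t)\,\partial_w+\omega(t-2)\sum_jt^jY_j.\end{aligned}\tag{12}$$
We denote its time parameter by $\tau$. The *length* of a control is $\int|u|\,d\tau$.

All trajectories from $o$ of length at most $10$ stay in a compact set independent of $k_0$. Indeed, one bounds successively $t$, $w$, $x$, $\theta$ and the rest of $\mu$, and the equation for $g$ is then linear. The same holds if some stages, or the terms containing the $Z_j$, are deleted.

**Lemma 5.** *The fields $X_0,X_1,X_2$ are bracket generating on $M$.*

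*Proof.* Suppose first that $t<3$. The field $X_2$ commutes with $V$ and with every $Z_j$. By nilpotency, $\operatorname{ad}_{X_2}^l\partial_t=0$ for $l>\nu$. For such $l$,
$$\operatorname{ad}^l_{X_2}X_0=\omega(3-t)\,\omega(5-t)^l\sum_j\frac{d^l(w^{\nu+j})}{dw^l}Z_j.$$
This triangular system yields every $Z_j$. Then $X_2$ yields $\partial_w$, and $X_0$ yields $\partial_t$.

Now fix a value $t=t_*\ge3$. There $X_0-\partial_t$ vanishes to infinite order, so we may replace $X_0$ by $\partial_t$. Brackets with $\partial_t$ differentiate the coefficients of $X_1$ and $X_2$ in (12). Each coefficient is either flat at $t_*$ or a nonzero analytic germ. For each of the two fields, the nonzero analytic germs are linearly independent, since they involve distinct powers of $t$ or distinct essential singularities.

Hence constant linear combinations of these brackets restrict, on the slice $\{t=t_*\}$, to all the $Y_j$, to all $E_i$ with $t_i<t_*$, and to $E_w+W$ if $t_*<5$. These fields are tangent to the slice, so their brackets can be computed in it. The $Y_j$ generate all directions of $G$. We obtain $E_w$ because $t_*<5$ or $t_*>4$. So we obtain the whole tangent space. ∎

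### 4.2. Reference controls

We choose first a small $\varepsilon>0$ and then a large $k_0$. A reference control is specified by a sign for every bit, a number $T\in[7,8]$, and a vector $\pi=(\pi_i)$ with
$$\pi_\sigma=0,\qquad -2\varepsilon\le\pi_h\le-\varepsilon,\qquad|\pi_i|\le\varepsilon\ \text{ for all other }i.$$

Define a smooth function $\psi(t)$ as follows. For $t\ge1$ put $\psi=\sum_i\pi_ie_i$. On each steering window $J$ of stage $k$ put $\psi=\kappa_k\beta$, where $\kappa_k\in(0,a_k]$ is determined by
$$\int_J\frac{\beta\psi}{\sqrt{1-\psi^2}}\,dt=\xi_k.\tag{13}$$
Such a $\kappa_k$ exists because $\int\varphi_J^2\ge1$. Elsewhere put $\psi=0$. Our choices ensure that $|\psi|\le C\varepsilon\le\frac14$ on $[-10,10]$.

The *reference control* is
$$u=\big(\sqrt{1-\psi(t)^2},\ \pm\psi(t),\ 0\big),$$
run from $t=0$ to $t=T$. In the first steering window of a bit we use the sign of that bit, and in the second the opposite sign. For $t\ge1$ we use $+$. This control has unit speed. Its length $\mathcal L<10$ does not depend on the signs.

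Along its trajectory, $w=0$ for $t\le4$, so the terms with $Z_j$ vanish. By (13), we have $x=\pm\xi_k$ in writing windows and $x=0$ in checking windows. Thus $D$ stays zero for $t\le 1$, and each bit adds $\pm\Delta_k/2$ to $\sigma$. In the reading window, $\sigma$ has a value $\sigma_k\in\Delta_k\mathbb Z$, and the digit $\sigma_k/\Delta_k \bmod n_k$ is applied. At $t=1$ we therefore have
$$x=D=w=0,\qquad(p,\theta,h)\in\mathcal A,\qquad g=b\in\mathcal B,\qquad(\alpha,\varsigma)\in\mathcal C.$$

Put $m_i=\int e_i(t)u_1\,d\tau$. Write $m^{\mu}$ for the part of this vector that corresponds to $\mu$, and $(m^{(1)},m^{(2)})$ for the part that corresponds to $H_0$. In terms of the values at $t=1$, the endpoint is given by $t=T$ and
$$\begin{aligned}\mu_{\rm end}&=(0,\sigma,0,0,p,\theta,h,\alpha,\varsigma)+m^\mu,\\ \tilde g_{\rm end}&=b\,e^\varsigma\,[\alpha;\ p,\ m^{(1)},\ v(\theta)+m^{(2)}].\end{aligned}\tag{14}$$

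Call a reference control *paired* if, in every stage $k$, its first $2k^3$ signs form $k^3$ consecutive pairs, each equal to $(+,-)$ or $(-,+)$. Reversing any collection of these pairs does not change the trajectory for $t\ge1$. Let $K_0$ be the set of endpoints of paired reference controls. It is compact, being a continuous image of a compact parameter space.

**Lemma 6.** *The set $K_0$ has positive measure in $M$.*

*Proof.* Prescribe all the digits and a number $\sigma^*\in[0,\Delta_{k_0}]$. Choose $\sigma_k\in\Delta_k\mathbb Z$ in the residue class of the $k$-th digit, with $|\sigma_k-\sigma^*|\le n_k\Delta_k$. By (9), a paired sequence of signs realizes these values. So at $t=1$ the data range over all of $\mathcal A\times\mathcal B\times\mathcal C$, and independently $\sigma=\sigma^*$ ranges over an interval.

For fixed $T$, the map $(\pi_i)_{i\ne\sigma}\mapsto(m_i)_{i\ne\sigma}$ has Jacobian matrix
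$$\Big(\int_1^Te_ie_j\,(1-\psi^2)^{-3/2}\,dt\Big)_{i,j\ne\sigma}.$$
It is positive definite, since the $e_i$ are linearly independent on $(6,7)$. So the image of this map has nonempty interior.

Now apply Fubini's theorem to (14), using the coordinates (8) on each coset $bG'$. The variables $T$, $bG'$, $(\alpha,\varsigma)$ and $p$ range independently over sets of positive measure. When they are fixed, the remaining coordinates $(c_1,c_2,\mu_{\rm end})$ cover a nonempty open set as $\pi$ and $\sigma^*$ vary. ∎

## 5. The reference controls are optimal

**Proposition 7.** *Let $\varepsilon$ be small enough, and then $k_0$ large enough. Suppose that a unit-speed control of length $\mathcal L'$ steers $o$ to the endpoint of a reference control of length $\mathcal L\ge\mathcal L'$. Then it is itself a reference control with the same $T$ and $\pi$. In particular $\mathcal L'=\mathcal L$.*

*Proof.* Let $u$ be the competing control. The unprimed symbols $p,\theta,h,b,\alpha,\varsigma,m$ refer to the reference control, as in (14).

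**Step 1: calibration.** Along the competing trajectory, let $\bar u$ be obtained from $u$ by replacing $u_1$ with $|u_1|$ whenever $t\le1$. Put $u^*=(\sqrt{1-\psi(t)^2},\psi(t),0)$ and
$$\rho^2=\frac12\int|\bar u-u^*|^2d\tau,\qquad I'=\int_{\{t\le1\}}\psi|u_1|\,d\tau,\qquad m_i'=\int e_i(t)u_1\,d\tau .$$
Since $1=\frac12|\bar u-u^*|^2+\bar u\cdot u^*$ and $\dot t=u_0$,
$$\mathcal L'=\rho^2+\int_0^T\sqrt{1-\psi^2}\,dt+I'+\pi\cdot m'.$$
For the reference control the same identity holds with $\rho=0$ and with $I=\sum_k4P_k\kappa_k\xi_k$ in place of $I'$. Hence
$$0\ge\mathcal L'-\mathcal L=\rho^2+(I'-I)+\pi\cdot(m'-m).\tag{15}$$
In particular $\rho^2\le C\varepsilon$. By Cauchy–Schwarz, $\int|u_2|\le5\rho$. Wherever $u_0<0$ we have $1-\bar u\cdot u^*\ge\frac12$. Therefore
$$t(\tau_2)\ge t(\tau_1)-2\rho^2\qquad\text{whenever }\tau_1\le\tau_2.\tag{16}$$

**Step 2: a simplified system.** Delete from (12) the terms with $Z_j$, and all stages with $\ell_k\le2\rho^2$.

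Along the competing trajectory the deleted terms are $O(\rho^\nu)$. For the stages this follows from (10). The terms with $Z_j$ are nonzero only when $t<3$. At such a time, (16) shows that $t$ has never exceeded $4$, so $|w|\le\int|u_2|\le5\rho$.

By Gronwall's inequality, the trajectory of the simplified system with the same control $u$ ends within $C\rho^\nu$ of the point (14). It has the same component $t(\tau)$. From now on we work with this simplified trajectory.

**Step 3: the computation.** By (16), between its first entry into a remaining window and its last exit from it, the trajectory meets no other window. The windows are thus completed one at a time, in order. Each non-steering window $J$ acts exactly as the time-one map of $V_J$. This is because $\int\varphi_J(t)\dot t\,d\tau=1$, while the only other variables that move meanwhile are $t$ and $w$.

Let $\tau_*$ be the first time at which $t=3/2$. After that time $t>1$. Write $x_*$ and $D_*$ for the values of $x$ and $D$ at $\tau_*$. Put
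$$\Theta=\rho+D_*,\qquad S=\sum_{k\ge k_0}P_ka_k^{3/4}.$$
The number $D_*$ is a sum of nonnegative terms $a_k(x^2-\xi_k^2)^2$ and $a_kx^4$. Before $\tau_*$ we have $|x|\le10\sup\beta$, and so $D_*\le CS$. Taking $k_0$ large, we may assume that $8S$, $|x_*|$ and $D_*$ are at most $\varepsilon$, and that all slopes $\theta$ occurring in $\mathcal A$ have norm at most $\varepsilon$.

Each term of the sum is at most $D_*$. Hence, in a remaining stage $k$,
$$\begin{aligned}\big||x|-\xi_k\big|&\le(D_*/a_k)^{1/4}&&\text{in writing windows},\\ |x|&\le(D_*/a_k)^{1/4}&&\text{at the start and end of each bit}.\end{aligned}\tag{17}$$
A steering window contributes to $I'$ at least $\kappa_k$ times the absolute change of $x$ across it. By (17), this is at least $\kappa_k\xi_k-2a_k^{3/4}D_*^{1/4}$. The deleted stages contribute at most $\sum_{\ell_k\le2\rho^2}4P_ka_k^4\le C\rho^3$ to $I$. Therefore
$$I'-I\ge-\varepsilon D_*^{1/4}-C\rho^3.\tag{18}$$

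By (17), each writing window of stage $k$ adds $\pm\Delta_k/2+O(a_k^{3/4}D_*^{1/4})$ to $\sigma$. In the reading window of stage $k$, the variable $\sigma$ is therefore within $CSD_*^{1/4}\le D_*^{1/4}$ of $\Delta_k\mathbb Z$.

Let $k_*$ be the first stage that is deleted or satisfies $\Delta_{k_*}<4D_*^{1/4}$, with $k_*=\infty$ if there is none. Each stage before $k_*$ applies a digit exactly. If $k_*<\infty$, then $\Theta\ge2^{-Ck_*^{5/2}}$. So the stages from $k_*$ on move the data by at most
$$C2^{-ck_*^3}\le C\Theta^\nu .$$
The same bound holds for the effect of any sequence of digits from stage $k_*$ on. Complete the sequence of digits arbitrarily. We conclude that the data at time $\tau_*$ lie within $C\Theta^\nu$ of some
$$(p',\theta',h')\in\mathcal A,\qquad b'\in\mathcal B,\qquad(\alpha',\varsigma')\in\mathcal C.$$

**Step 4: the endpoint.** Put
$$\lambda=\int_0^{\mathcal L'}\omega(5-t)u_2\,d\tau,\qquad\Lambda=D_*+x_*^2+\lambda^2,\qquad\Xi=\Lambda+|\theta'-\theta|.$$
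Then $\Xi\le C\varepsilon$.

After $\tau_*$, the simplified system can be integrated in the second coordinates. The fields $Y_j$ multiply $\tilde g$ on the left by an element of norm at most $C\int|u_2|\le C\rho$. On the right, $\tilde g$ is multiplied first by $e^{(\lambda-w(\tau_*))W}$ and then by $[0;0,m'^{(1)},m'^{(2)}]$. The order is as stated because $W$ acts only for $t<5$, the group $H_0$ acts only for $t>6$, and (16) holds.

A matrix within $C\Theta^\nu$ of $\mathbf 1$ has norm $\|\cdot\|$ at most $C\Theta$. So the errors from Steps 2 and 3 can be absorbed into the left factor. Using (7) and (11), we find that the point (14) satisfies
$$\begin{aligned}\mu_{\rm end}&=(x_*,\sigma(\tau_*),D_*,\lambda,p',\theta',h',\alpha',\varsigma')+m'^{\mu}+O(\Theta^\nu),\\ \tilde g_{\rm end}&=g_*b'e^{\varsigma'}\,[\alpha'+\lambda;\ p'+\Lambda v(\theta'),\ 2\lambda v(\theta')+m'^{(1)},\ v(\theta')+m'^{(2)}],\end{aligned}\tag{19}$$
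for some $g_*$ with $\|g_*\|\le C\Theta$.

Compare (14) and (19). We get $b^{-1}g_*b'\in G'$, and so $|b^{-1}g_*b'-\mathbf 1|\le C\Theta^{600}$ by (6). The inverse of (8) is Lipschitz on compact sets. Hence $|\varsigma'-\varsigma|\le C\Theta^{600}$, and the entries of the two elements of $H$ in (14) and (19) agree up to $C\Theta^{600}$. In particular
$$|p'+\Lambda v(\theta')-p|\le C\Theta^{600}.$$
By (4),
$$h'-h\ge\Xi^{1/8}-C\Theta^3.$$

Comparing the remaining entries of (14) and (19) gives
$$m_h'-m_h=h-h'+O(\Theta^3),\qquad|m_i'-m_i|\le C(\Xi^{1/2}+\Theta^3)\quad(i\ne h,\sigma).$$
Since $\pi_\sigma=0$ and $-2\varepsilon\le\pi_h\le-\varepsilon$, we obtain
$$\pi\cdot(m'-m)\ge\varepsilon\,\Xi^{1/8}-C\varepsilon(\Xi^{1/2}+\Theta^3).\tag{20}$$

**Step 5: conclusion.** Insert (18) and (20) into (15), and use $D_*\le\Xi$. This gives
$$0\ge\rho^2-C\rho^3+\varepsilon\big(\Xi^{1/8}-C\,\Xi^{1/4}\big).$$
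The constants do not depend on $\varepsilon$ or $k_0$, and $\rho^2,\Xi\le C\varepsilon$. For small $\varepsilon$ this forces $\rho=\Xi=0$.

Thus $\bar u=u^*$, no stage was deleted, and $D_*=0$. By (17), the variable $x$ goes from $0$ to $\pm\xi_k$ and back in each bit. By (13), $\int\beta|u_1|\,d\tau=\xi_k$ on each steering window. So $u_1$ has constant sign there, and the two signs in a bit are opposite. Hence $u$ is a reference control. ∎

We now fix $\varepsilon$ and $k_0$.

**Lemma 8.** *Every reference control is singular.*

*Proof.* In both steering windows of the first bit, replace $\kappa_{k_0}$ by $\kappa_{k_0}+\delta$. The length has positive derivative in $\delta$. The value of $x$ in the writing window changes by $O(\delta)$, and $x$ still returns exactly to $0$.

Both coefficients of the writing field have zero derivative at $x=\pm\xi_{k_0}$. So the state after this bit changes by $O(\delta^2)$, and hence so does the endpoint.

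Reparametrize these controls with constant speed on $[0,1]$ and differentiate at $\delta=0$. We obtain a vector in the kernel of the differential of the endpoint map on which the differential of the energy is nonzero. By Proposition 7, the reference control minimizes the energy among controls with the same endpoint. By the Lagrange multiplier rule, the differential of the endpoint map cannot be surjective. ∎

## 6. An equiregular lift

Fix $r\ge3$ and put $X_i=0$ for $3\le i<r$. Proposition 7 and Lemma 8 remain true, since the extra controls only add length. Identify $M$ with $\mathbb R^{N_0}$, and let $M_0$ be an open ball containing the closure of the union of all reference trajectories.

A *lift* is a family of vector fields on $\hat M=M_0\times\mathbb R^{N_1}$ of the form
$$\hat X_i=X_i+\sum_{a=1}^{N_1}f_i^a(q,\zeta)\,\partial_{\zeta_a},\qquad 0\le i<r.$$
Trajectories of a lift project to trajectories in $M$ with the same control. We again write $o$ for the point $(o,0)$.

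Let $\mathfrak f_j$ be the degree $j$ part of the free Lie algebra on $r$ generators. Vector fields are *free of order $s$* at a point if evaluation of their brackets there is injective on $\mathfrak f_1\oplus\dots\oplus\mathfrak f_s$. We use the following result of Hörmander and Melin [HM]: *if the $\hat X_i$ are free of order $s$ at a point, then there is a smooth function $\phi$ for which the values $\hat X_{i_1}\cdots\hat X_{i_l}\phi$ at that point, for $0\le l\le s$, are arbitrarily prescribed.*

**Lemma 9.** *There is a lift whose growth vector is everywhere maximal, and whose reference trajectories all exist and stay in one compact set. These properties persist under perturbations of the $f_i^a$ that are supported in a fixed compact set and are small in $C^\infty$.*

*Proof.* By Lemma 5, for large $s$ the brackets of length at most $s$ span $TM_0$. Put $N_1=\sum_{j\le s}\dim\mathfrak f_j$. Witt's formula gives $\dim\mathfrak f_j\sim r^j/j$, so $\dim\mathfrak f_{s+1}/N_1\to r-1\ge2$. Choose $s$ so large that also
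$$\dim\mathfrak f_{s+1}-N_0+1>N_0+N_1.\tag{21}$$

Start with the lift whose vertical parts are the generators of the free nilpotent group of step $s$ on $\mathbb R^{N_1}$. It is free of order $s$ everywhere, and its reference trajectories stay in a compact set.

Consider the open set of $s$-jets of $f=(f_i^a)$ for which the lift is free of order $s$. For such a jet, let $\mathcal D^s$ be the span of the brackets of length at most $s$. It has codimension $N_0$. The brackets of length $s+1$ define a linear map
$$\Psi:\mathfrak f_{s+1}\to T\hat M/\mathcal D^s.$$
Locally, identify the quotient with a fixed complement of $\mathcal D^s$. We claim that $\Psi$, as a function of the jet, is a submersion.

Vary $\hat X_i$ in the direction $\phi_i\,\partial_{\zeta_a}$. By [HM] we can require, at the base point, that $\hat X_{i_1}\cdots\hat X_{i_l}\phi_i=0$ for $l<s$, and that the numbers
$$c_{i_1\dots i_si}=\hat X_{i_1}\cdots\hat X_{i_s}\phi_i$$
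be arbitrary. By the Leibniz rule, the first variation of the operator $\hat X_{i_1}\cdots\hat X_{i_l}$ at that point is zero for $l\le s$, and equals $c_{i_1\dots i_{s+1}}\partial_{\zeta_a}$ for $l=s+1$.

So $\mathcal D^s$ does not change to first order, while $\Psi$ changes by an arbitrary linear functional on $\mathfrak f_{s+1}$ times $\partial_{\zeta_a}$. The vectors $\partial_{\zeta_a}$ span the quotient, because $\mathcal D^s$ projects onto $TM_0$. This proves the claim.

The jets at which $\Psi$ is not onto thus form a finite union of submanifolds of codimension at least $\dim\mathfrak f_{s+1}-N_0+1$. By (21), this exceeds $\dim\hat M$. By Thom's jet transversality theorem, an arbitrarily Whitney-small perturbation of $f$ avoids them.

The resulting lift is free of order $s$, and its brackets of length at most $s+1$ span $T\hat M$. This is the maximal growth vector. It is an open condition on $s$-jets, and the statements about trajectories follow from Gronwall's inequality. ∎

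It remains to spread the endpoints in the new variables $\zeta$. For this we use the pairs of signs that were left free.

**Lemma 10.** *The lift in Lemma 9 can be chosen with the following further property. There are two different finite strings of signs of equal length, and a compact set $K\subset\hat M$ of positive measure, such that, for each of the two strings, every point of $K$ is reached by a reference control beginning with that string.*

*Proof.* Let $k_1>k_0$ be large. For each writing window $J$ of a stage $k\ge k_1$, choose a vector $\mathsf v_J$ uniformly in $[-1,1]^{N_1}$, independently. Add to $\hat X_0$ the field
$$\sum_Ja_k\,\varphi_J(t)\,x\ \mathsf v_J\cdot\partial_\zeta,$$
multiplied by a fixed cutoff equal to $1$ on a compact neighbourhood of the closure of the union of the reference trajectories. This perturbation tends to zero in $C^\infty$ as $k_1\to\infty$, uniformly in $\mathsf v=(\mathsf v_J)$. So the conclusions of Lemma 9 persist, and the reference trajectories stay where the cutoff equals $1$.

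A *prefix* $\mathbf a$ is a choice of orientation for all the pairs in the stages before $k_1$. There are at least $2^{(k_1-1)^3}$ prefixes. Let $K_{\mathbf a}(\mathsf v)\subset\hat M$ be the compact set of endpoints of paired reference controls with prefix $\mathbf a$. We claim that
$$\mathbb E\,|K_{\mathbf a}(\mathsf v)|\ge c\,a_{k_1}^{4N_1}|K_0|.\tag{22}$$

Fix $q\in K_0$ and a paired control with prefix $\mathbf a$ that reaches $q$. Reorient its pairs in the stages $k\ge k_1$ by independent fair coins. All the resulting trajectories end above $q$. Let $\mathsf P_{\mathsf v}$ be the law of their final coordinate $\zeta$.

Consider two outcomes of the coins whose signs first differ at a bit of stage $k$, with writing window $J$. Write $\zeta(t)$ and $\zeta'(t)$ for their vertical components. In $J$, one has $x=\xi_k$ and the other has $x=-\xi_k$. The linearized vertical flow from a time in $J$ to $t=1$ is $\mathrm{Id}+O(2^{-k})$. Hence
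$$\frac{\partial\big(\zeta(1)-\zeta'(1)\big)}{\partial\mathsf v_J}=\pm2a_k^4\big(\mathrm{Id}+O(2^{-k})\big).$$
With the other random vectors fixed, the map $\mathsf v_J\mapsto\zeta(1)-\zeta'(1)$ therefore multiplies distances on the cube by at least $a_k^4$.

For $t\ge1$ the two trajectories have the same control and the same projection to $M$. So $|\zeta(1)-\zeta'(1)|\le C|\zeta(T)-\zeta'(T)|$. It follows that, with respect to the random choice of $\mathsf v$,
$$\mathbb P\{|\zeta(T)-\zeta'(T)|\le\delta\}\le C(\delta/a_k^4)^{N_1}.$$
Two independent outcomes of the coins first differ in a given stage $k>k_1$ with probability at most $2^{-(k-1)^3}$. Summing over $k\ge k_1$, we obtain
$$\mathbb E\,(\mathsf P_{\mathsf v}\times\mathsf P_{\mathsf v})\{|\zeta-\zeta'|\le\delta\}\le C\delta^{N_1}a_{k_1}^{-4N_1}.$$

Let $n(\delta)$ be the number of cubes of the $\delta$-grid that meet the support of $\mathsf P_{\mathsf v}$. By Cauchy–Schwarz, the quantity under the expectation is at least $1/n(\delta)$. By Jensen's inequality,
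$$\mathbb E[\delta^{N_1}n(\delta)]\ge c\,a_{k_1}^{4N_1}.$$
As $\delta\to0$, the quantity $\delta^{N_1}n(\delta)$ converges boundedly to the measure of that compact support. The support lies in the fibre of $K_{\mathbf a}(\mathsf v)$ over $q$. Integrating over $q\in K_0$ proves (22).

By (22) and Lemma 6,
$$\mathbb E\sum_{\mathbf a}|K_{\mathbf a}(\mathsf v)|\ge c\,2^{(k_1-1)^3}a_{k_1}^{4N_1}|K_0|\longrightarrow\infty\qquad(k_1\to\infty).$$
All the sets $K_{\mathbf a}(\mathsf v)$ lie in one fixed compact set. So for some $k_1$ and $\mathsf v$, two of them, with different prefixes, intersect in a set of positive measure. There are only finitely many strings of signs in the stages before $k_1$. Passing to a compact subset of positive measure, we may therefore fix both strings. ∎

**Proof of Theorem 1.** Take the lift and the set $K$ from Lemma 10. The manifold $\hat M$ is diffeomorphic to $\mathbb R^N$, with $N=N_0+N_1$. The fields $\hat X_i$ span a distribution of rank $r$ that satisfies (a).

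Declare the $\hat X_i$ orthonormal. Then multiply the metric by a smooth function that is at least $1$, equals $1$ on a compact neighbourhood of the reference trajectories, and grows fast enough to make the metric complete.

*Part (b).* Let $q\in K$ be reached by a reference control of length $\mathcal L$. The control of any minimizer from $o$ to $q$ satisfies $\int|u|\le\mathcal L$. Project it to $M$. By Proposition 7 it is a reference control, up to reparametrization. In particular, the lifted reference trajectories ending in $K$ are minimizers.

By Lemma 8 this control is singular in $M$. It is then singular in $\hat M$ too, because the endpoint map in $M$ is the projection of the endpoint map $\mathcal E$ in $\hat M$.

The exponential map at $o$ factors through $\mathcal E$. So a curve that is both normal and singular ends at a critical value of the exponential map. By Sard's theorem these values form a null set. Replace $K$ by a compact subset of positive measure that avoids them. This proves (b).

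*Part (c).* Let $u\in L^2([0,1],\mathbb R^r)$ be a constant-speed minimizing control to $q\in K$. Since it is not normal, there is $u'\in\ker d\mathcal E(u)$ with $\langle u,u'\rangle<0$. For small $\delta>0$, the point $q_\delta=\mathcal E(u+\delta u')$ satisfies
$$|q_\delta-q|\le C\delta^2,\qquad d(o,q_\delta)\le\|u+\delta u'\|_{L^2}\le d(o,q)-c\delta,$$
with constants depending on $u$ and $u'$. This gives the inequality in (c). The other assertions follow, since semiconcave functions are locally Lipschitz.

*Part (d).* Consider the first bit at which the two strings of Lemma 10 differ. Let $o^+$ and $o^-$ be the points of the two trajectories at the centre of its writing window. They are distinct, since their $x$-coordinates are nonzero and opposite. They are reached from $o$ after the same length $\ell$. For every $q\in K$, each of them lies on a minimizer from $o$ to $q$. Hence
$$d(o^+,q)=d(o,q)-\ell=d(o^-,q).\qquad∎$$
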